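# Instantaneous Navier–Stokes blow-up below the Type I rate, and sharp thresholds at the endpoint $L^2_tL^\infty_x$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheskidov, Dai and Palasek showed that a smooth periodic Navier–Stokes flow can lose uniqueness through an instantaneous blow-up at the rate $t^{-1/2}$. We determine which slower rates occur. Under mild regularity assumptions on $g$, blow-up at the rate $g(t)$ is possible if and only if $\int_0g^2\,dt=\infty$. This holds for every smooth datum, on $\mathbb T^d$ and $\mathbb R^d$, for all $d\ge2$. We also find the exact threshold in the space variable: uniqueness holds in $L^2_t\exp(L^\beta)$ if and only if $\beta\ge2$. Finally, the blow-up can be confined to a set of Hausdorff dimension at most $d-1$.

## 1. Introduction

Let $d\ge2$, $0<T<\infty$, and $D=\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ or $D=\mathbb R^d$. We consider
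$$\partial_tu-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0 .$$
A solution is *regular* on an interval $I$ if it lies in $C(I;H^m)$ for every $m$. As in [CDP], a *weak solution* is a divergence-free $u\in L^2(D\times(0,T))$ that satisfies the equation and the initial condition against smooth divergence-free test fields (Schwartz in $x$ on $\mathbb R^d$).

Let $U$ be regular on $[0,T]$. An *instantaneous blow-up from $U$* is a weak solution $u$ with datum $U(0)$ that is regular on $(0,T]$ and satisfies $\|u(t)\|_\infty\to\infty$ as $t\downarrow0$. We place the blow-up time at $0$. If $U$ is also defined for negative times, extending $u$ by $U$ gives the formulation of [CDP].

### Previous results

Weak solutions are unique in $L^2_tL^\infty_x$, and are not unique in $L^p_tL^\infty_x$ for $p<2$ (Cheskidov–Luo [CL]).

For smooth data, the best result near this endpoint that I know is that of Cheskidov–Dai–Palasek [CDP, Theorem 1.1]. On $\mathbb T^d$ they construct an instantaneous blow-up with
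$$0<\limsup_{t\downarrow0}\sqrt t\,\|u(t)\|_\infty<\infty .$$
It lies in the Koch–Tataru space, in $L^2_tL^p_x$ for all $p<\infty$, and, when $d\ge3$, in $L^\infty_t\dot W^{-1,\infty}$. It also satisfies Orlicz weakenings of the $L^2_tL^\infty_x$ and Beale–Kato–Majda conditions.

For rough data, non-uniqueness of solutions smooth for $t>0$ was proved in [CP, MNY], and in the Leray–Hopf class in [HQSZ]. The closest result to ours is by Chen–Liu–Yin [CLY]. For a dense set of specially constructed rough periodic data, they obtain two such solutions in $C_t\dot B^{-1}_{\infty,q}\cap L^{2,q}_tL^\infty_x$ for all $q>2$. They also prove that such solutions are unique in $C_t\dot B^{-1}_{\infty,q}$ for $q\le2$.

The Besov non-uniqueness results of [F, CH1] do not require smoothness for $t>0$. An inverse cascade is also used in [CH2], of which I have seen only excerpts, to construct global smooth solutions from infinite-energy data.

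### New results

A *gauge* is a nonincreasing function $g:(0,T]\to(0,\infty)$ such that, for some $C_g\ge1$ and $\gamma_g\in(0,\frac12)$,
$$g(t/2)\le C_g\,g(t),\qquad C_g^{-1}t^{-\gamma_g}\le g(t)\le C_g\,t^{-1/2}.$$
For nondecreasing $\Theta:[2,\infty)\to[1,\infty)$, the Yudovich space $\mathcal Y_\Theta$ has norm $\sup_{p\ge2}\|f\|_p/\Theta(p)$.

**Theorem 1.** *Let $U$ be regular on $[0,T]$, let $g$ be a gauge with $\int_0^Tg^2\,dt=\infty$, let $B_0\subset D$ be an open ball, and let $\varepsilon>0$. There is an instantaneous blow-up $u$ from $U$ with the following properties.*

* **(a)** $\|u(t)-U(t)\|_\infty\le\varepsilon g(t)$ *and* $\|\nabla^nu(t)\|_\infty\le C_nt^{-n/2}g(t)$ *for $0<t\le T$ and $n\ge0$.*
* **(b)** *There is a compact null set $K\subset\overline{B_0}$ such that $u$ is bounded on $\{\operatorname{dist}(x,K)\ge\delta\}\times(0,T]$ for every $\delta>0$.*
* **(c)** $\limsup_{t\downarrow0}\|u(t)\|_\infty/g(t)>0$.
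* **(d)** *$u-U\in L^\infty(0,T;\dot W^{-1,\infty})$, $u(t)\to U(0)$ weak-∗ in $BMO^{-1}$, and $u$ has finite Koch–Tataru norm.*
* **(e)** *If $q<\infty$ and $\sqrt t\,g\in L^q(dt/t)$, then $u-U\in C([0,T];\dot B^{-1}_{\infty,q})$.*
* **(f)** *$u\in L^2(0,T;\mathcal Y_\Theta)$ whenever $\sum_k\Theta(k)^{-2}<\infty$.*

The condition $\int g^2=\infty$ is necessary for (a), by uniqueness in $L^2_tL^\infty_x$.

The choice $g=t^{-1/2}$ gives the Type I blow-up of [CDP], now also on $\mathbb R^d$, and with the $\dot W^{-1,\infty}$ bound also for $d=2$. But one may also take, near $t=0$,
$$g(t)=\big(t\,\log\tfrac1t\,\log\log\tfrac1t\big)^{-1/2}.$$
Thus a fluid at rest can start moving with $\sqrt t\,\|u(t)\|_\infty$ uniformly small and tending to $0$. The same $g$ gives non-uniqueness in the classes of [CLY] for *every smooth* datum, with the classical solution as one of the two solutions.

**Theorem 2 (sharp thresholds).** *Let $U$ be regular on $[0,T]$.*

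* **(i)** *Let $\mathcal X$ be a rearrangement-invariant Banach function space on $(0,T)$ containing $L^p$ for some $p<\infty$. Then $U$ is the only weak solution with datum $U(0)$ and $\|u(\cdot)\|_\infty\in\mathcal X$ if and only if $\mathcal X\subset L^2$.*
* **(ii)** *$U$ is the only weak solution with datum $U(0)$ in $L^2(0,T;\mathcal Y_\Theta)$ if and only if $\sum_k\Theta(k)^{-2}=\infty$.*

So the time integrability in $L^2_tL^\infty_x$ cannot be weakened to any larger rearrangement-invariant space, while the space integrability can. On $\mathbb T^d$, the choice $\Theta(p)=p^{1/\beta}$ gives $\mathcal Y_\Theta=\exp(L^\beta)$, and the threshold is $\beta=2$.

**Theorem 3 (small singular set).** *In Theorem 1, suppose also that $\inf_tt^\gamma g(t)>0$ for every $\gamma<\frac12$. Then there is an instantaneous blow-up from $U$ satisfying (a) and (b) with $\dim_HK\le d-1$.*

We do not claim that $d-1$ is optimal. We do not address the weakened Beale–Kato–Majda bound of [CDP], or the conjecture of [CDP2] on instantaneous blow-up with bounded energy.

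### Method and credit

The inverse cascade and the nested supports come from [CP, CDP]: a decaying shear wave leaves behind the divergence of its time-integrated Reynolds stress. Spreading this stress over many widely separated frequencies appears in [CLY].

To reach every $g\notin L^2$, we must allow frequencies with bounded ratios. We put them all into one shear profile, so that they do not interact at leading order. A complex Riesz product, as in Salem–Zygmund [SZ], keeps the potential of this profile bounded. Different directions are separated by Mikado tubes [DS] when $d\ge3$, and by a sign decomposition when $d=2$. The blow-up solution is a limit of exact regular solutions. The uniqueness proof follows the idea of Yudovich [Y].

## 2. Preliminaries

Write $E=L^2\cap L^\infty$, let $\mathbb P$ be the Leray projection, and set $(\operatorname{div}G)_i=\sum_l\partial_lG_{il}$. Matrices carry the Frobenius norm. Put
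$$\mathcal DG(t)=\int_0^te^{(t-\tau)\Delta}\mathbb P\operatorname{div}G(\tau)\,d\tau .$$
Constants may depend on $d$ and $T$. We may assume that $B_0$ has radius at most $1$, and we use Euclidean coordinates on it. We use three standard facts.

**(F1)** The kernels of $e^{t\Delta}\mathbb P\operatorname{div}$ and $e^{t\Delta}\operatorname{div}$ are bounded by $C(|x|+\sqrt t)^{-d-1}$ (see [KT]). So these operators have norm at most $Ct^{-1/2}$ on every $L^p$, and at most $Ct^{-(d+1)/2}$ from $L^1$ to $L^\infty$.

**(F2)** Weak solutions satisfy $u=e^{t\Delta}u(0)-\mathcal D(u\otimes u)$ [FJR].

**(F3)** A divergence-free datum in $\bigcap_mH^m$ has a unique regular solution, which continues as long as it stays bounded. A bound in $L^\infty(\tau,T;E)$ gives bounds in every $H^m$ on $[2\tau,T]$. If $\|u(s)\|_\infty\le L$, then $\|\nabla^nu(t)\|_\infty\le C_nL(t-s)^{-n/2}$ for $0<t-s\le c_nL^{-2}$ [KNSS, §4].

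### Uniqueness

**Proposition 4.** *If $\sum_k\Theta(k)^{-2}=\infty$, then two weak solutions $u^1,u^2\in L^2(0,T;\mathcal Y_\Theta)$ with the same $L^2$ datum coincide.*

*Proof.* Let $w=u^1-u^2$, $z=|u^1|+|u^2|$ and $y(t)=\int_0^t\|zw\|_2\,d\tau$. This is finite because $u^i\in L^2_tL^4_x$. By (F2), $w=-\mathcal D(u^1\otimes w+w\otimes u^2)$. Plancherel's theorem gives $\int_0^\infty\|e^{t\Delta}\mathbb P\operatorname{div}G\|_2^2\,dt\le\|G\|_2^2$. So by Minkowski's inequality,
$$\|w\|_{L^2(0,t;L^2)}\le y(t).$$

Suppose $w\ne0$. For large $k$, choose $s_k$ with $y(s_k)=2^{-k}$. The intervals $J_k=(s_{k+1},s_k)$ are disjoint. Since $\|zw\|_2\le\|z\|_k\|w\|_2^{1-4/k}\|w\|_4^{4/k}$, Hölder's inequality in time gives
$$2^{-k-1}\le\|z\|_{L^2(J_k;L^k)}\,2^{-k+4}\,\|w\|_{L^2_tL^4_x}^{4/k}.$$
Hence $\Theta(k)\|z\|_{L^2(J_k;\mathcal Y_\Theta)}\ge1/64$ for large $k$. It follows that $\sum\Theta(k)^{-2}<\infty$, a contradiction. ∎

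### Norms for the errors

For $0<\gamma<\frac12$ define
$$\|r\|_{Z_\gamma}=\sup_{0<t\le T,\ 0\le s\le T}(t+s)^\gamma\|e^{s\Delta}r(t)\|_E,\qquad [\phi]_\gamma=\|e^{t\Delta}\phi\|_{Z_\gamma}=\sup_{0<s\le2T}s^\gamma\|e^{s\Delta}\phi\|_E .$$
By (F1) and the bound $\int_0^t(t+s-\tau)^{-1/2}\tau^{-1/2-\gamma}d\tau\le C_\gamma(t+s)^{-\gamma}$,
$$\|\mathcal DG\|_{Z_\gamma}\le C_\gamma\sup_tt^{1/2+\gamma}\|G(t)\|_E.\tag{1}$$
The same holds if $\mathbb P\operatorname{div}$ is replaced in $\mathcal D$ by $\operatorname{div}$ or by the identity.

**Lemma 5.** *Let $0<\alpha<2\gamma$, and let $X=\operatorname{div}G+Y$ with $G,Y$ smooth and supported in $B_0$. Then*
$$[X]_\gamma+[\mathbb PX]_\gamma\le C_{\alpha,\gamma}\|X\|_\infty^{1-\alpha}(\|G\|_\infty+\|Y\|_\infty)^\alpha .$$

*Proof.* For $2\le p<\infty$ and $s\le2T$,
$$\|e^{s\Delta/2}X\|_p\le C\min\{\|X\|_\infty,\ s^{-1/2}(\|G\|_\infty+\|Y\|_\infty)\}.$$
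Bound the minimum by the geometric mean with weights $1-\alpha$ and $\alpha$. The projection $\mathbb P$ is bounded on $L^p$, and $\|e^{s\Delta/2}\|_{L^p\to L^\infty}\le Cs^{-d/(2p)}$. Use $p=2$ for the $L^2$ norm, and $p$ with $\alpha/2+d/(2p)\le\gamma$ for the $L^\infty$ norm. ∎

Let $\beta\in C_c^\infty(B_0;\mathbb R^d)$ and $H=\operatorname{div}h$. Then $\beta H=\operatorname{div}(\beta\otimes h)-h\cdot\nabla\beta$, so
$$[\beta H]_\gamma+[\mathbb P(\beta H)]_\gamma\le C_\beta\|H\|_\infty^{1-\alpha}\|h\|_\infty^\alpha.\tag{2}$$
In particular, suppose $H$ is a mean-zero $2\pi/N$-periodic function of $\eta\cdot x$, where $|\eta|=1$. Taking $\alpha=\gamma$ gives
$$[\beta H]_\gamma+[\mathbb P(\beta H)]_\gamma\le C_\beta N^{-\gamma}\|H\|_\infty.\tag{3}$$

**Lemma 6 (stability).** *There is $\epsilon_\gamma>0$ with the following property. Let $u$ be regular on $[0,T]$, and let $\xi_n\in\bigcap_mH^m$ be divergence-free. Let $v_n\in C([0,T];E)$ satisfy $\|v_n(t)\|_\infty\le\epsilon_\gamma t^{-1/2}+L$, with $L$ independent of $n$. Suppose that*
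$$\mathcal E_n:=e^{t\Delta}\xi_n-\mathcal D(u\otimes v_n+v_n\otimes u+v_n\otimes v_n)-v_n\to0\quad\text{in }Z_\gamma .$$
*Then, for large $n$, the regular solution $u_n$ with datum $u(0)+\xi_n$ exists on $[0,T]$, and $u_n-u-v_n\to0$ in $Z_\gamma$.*

The fields $v_n$ need not be divergence-free. The case $v_n=0$ is continuous dependence on the datum in the norm $[\cdot]_\gamma$.

*Proof.* While $u_n$ exists, $w=u_n-u-v_n$ satisfies $w=\mathcal E_n-\mathcal DG$, where
$$G=(u+v_n)\otimes w+w\otimes(u+v_n)+w\otimes w .$$
Suppose $\sqrt t\,\|w(t)\|_\infty\le\epsilon_\gamma$ on $(0,T']$, as is true for small $T'$. There
$$\|G(t)\|_E\le(3\epsilon_\gamma t^{-1/2}+L')\|w(t)\|_E,\qquad L'=2L+2\|u\|_{L^\infty_{t,x}}.$$
The quantity $y=\sup_{t\le T'}t^\gamma e^{-\mu t}\|w(t)\|_E$ is finite. Use (F1), and use $e^{-\mu(t-\tau)}\le(\mu(t-\tau))^{-1/4}$ in the term containing $L'$. This gives
$$y\le\|\mathcal E_n\|_{Z_\gamma}+C_\gamma(\epsilon_\gamma+L'\mu^{-1/4})\,y .$$
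Take $\epsilon_\gamma=1/(4C_\gamma)$ and $\mu$ large. Then $y\le2\|\mathcal E_n\|_{Z_\gamma}$.

For large $n$, independently of $T'$, this improves the assumed bound to $\epsilon_\gamma/2$. By continuity and (F3), we may take $T'=T$. Finally, (1) gives $\|w\|_{Z_\gamma}\le C\|\mathcal E_n\|_{Z_\gamma}$. ∎

## 3. Shear profiles below a given gauge

Let $\langle\cdot\rangle$ denote the mean of a periodic function of $y\in\mathbb R$. The next lemma is the only place in the construction where $g\notin L^2$ is used.

**Lemma 7.** *Let $g\notin L^2$ be a gauge and let $0<\kappa\le1/C_g$. There are $N_n\to\infty$ and smooth, real, mean-zero, $2\pi/N_n$-periodic solutions $F_n(y,t)$ of the heat equation on $t\ge0$ such that $f_n=\partial_yF_n$ satisfies*
$$|F_n|\le2e,\qquad\langle F_n(\cdot,0)^2\rangle=2,\qquad\int_0^\infty\|f_n(t)\|_\infty^2\,dt\le C_1,\tag{4}$$
$$\|f_n(t)\|_\infty\le C_1\kappa g(t)\ \text{ on }(0,T],\qquad\|f_n(N_n^{-2})\|_\infty\ge C_1^{-1}\kappa g(N_n^{-2}).\tag{5}$$
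*Here $C_1$ depends only on $g$. The function $m_n(t)=\int_t^\infty\langle f_n^2\rangle\,d\tau$ decreases from $m_n(0)=1$. For every $\tau>0$,*
$$\sup_{t\ge\tau}\big(\|f_n(t)\|_\infty+m_n(t)\big)\to0\quad\text{as }n\to\infty.\tag{6}$$

*Proof.* Fix an integer $l_1\ge1$ with $16^{-l_1}\le T$. Let $l_{i+1}$ be the least $l>l_i$ with $g(16^{-l})\ge2g(16^{-l_i})$. Put $N_i=4^{l_i}$ and $g_i=g(N_i^{-2})$. Then $4N_i$ divides $N_{i+1}$, and $g_{i+1}\ge2g_i$. By monotonicity and the minimality of $l_{i+1}$,
$$\infty=\int_0^{16^{-l_1}}g^2\,dt\le16\sum_{l\ge l_1}16^{-l}g(16^{-l})^2\le C\sum_i(g_i/N_i)^2 .$$
Set $c_i=\kappa g_i/N_i\le1$. For each $n$, choose $n'\ge n$ with $1\le\sum_{i=n}^{n'}c_i^2\le2$. Define
$$P=\operatorname{Im}\prod_{i=n}^{n'}(1+\mathrm i\,c_i\cos N_iy)=\sum_{i=n}^{n'}P_i,\qquad P_i=c_i\cos(N_iy)\operatorname{Re}\prod_{n\le l<i}(1+\mathrm i\,c_l\cos N_ly).$$

Every partial product has mean $1$ and modulus at most $\exp(\frac12\sum c_i^2)\le e$. Thus $|P|\le e$ and $|P_i|\le ec_i$. The spectra of the $P_i$ lie in the disjoint sets $\{\frac23N_i\le|\xi|\le\frac43N_i\}$. The coefficient of $\cos N_iy$ in $P$ is $c_i$, so $\frac12\le\langle P^2\rangle\le e^2$.

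Put $F_n=(2/\langle P^2\rangle)^{1/2}e^{t\partial_y^2}P$. This gives the first two claims of (4). The energy identity gives $m_n(0)=1$. The Fourier coefficient at $N_n$ gives the lower bound in (5).

By Bernstein's inequality and heat decay on annuli [BCD, Lemmas 2.1 and 2.4],
$$\|f_n(t)\|_\infty\le C\sum_{i=n}^{n'}c_iN_ie^{-cN_i^2t}=C\kappa\sum_{i=n}^{n'}g_ie^{-cN_i^2t}.$$
This implies (6). It also gives $\int_0^\infty\|f_n\|_\infty^2\,dt\le C\sum_{i,l}c_ic_l4^{-|i-l|}\le C$.

It remains to prove the upper bound in (5). The $g_i$ with $N_i^2t\le1$ are at most $g(t)$ and grow geometrically, so their sum is at most $2g(t)$. If $N_i^2t>1$, the doubling condition gives $g_i\le C_g(N_i^2t)^{\log_2C_g}g(t)$. Because of the exponential factor, these terms contribute at most $C\kappa g(t)$. ∎

## 4. The two steps of the cascade

Let $\Lambda$ consist of the vectors $e_i$ and $(e_i\pm e_l)/\sqrt2$, $i<l$. Consider finite sums
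$$R=\sum_ja_j^2\,\theta_j\otimes\theta_j,\qquad S=\sum_j\sigma_j(\theta_j\otimes\eta_j+\eta_j\otimes\theta_j),$$
where $\theta_j\in\Lambda$, $\eta_j\perp\theta_j$ are unit vectors, and $a_j,\sigma_j\in C_c^\infty(B_0)$. We call $R$ a *split stress* if the $a_j$ have disjoint supports. We call $S$ a *shear stress* if the $\sigma_j$ have disjoint supports.

### From a split stress to a wave

Given a split stress $R\ne0$, choose unit vectors $\eta_j\perp\theta_j$ and set
$$W_n=\sum_ja_jf_n(\eta_j\cdot x,t)\,\theta_j,\qquad A_n=\sum_ja_jF_n(\eta_j\cdot x,t)\,\theta_j\otimes\eta_j,$$
$$S_n=(A_n+A_n^T)|_{t=0},\qquad\phi_n=\mathbb P\operatorname{div}S_n .$$
Then $S_n$ is a shear stress, and $|A_n|\le6\|R\|_\infty^{1/2}$. Some $|a_j|$ exceeds $\frac12\|R\|_\infty^{1/2}$ on a ball, and the period of $F_n$ tends to zero. So, for large $n$,
$$\|R\|_\infty^{1/2}\le\|S_n\|_\infty\le8\|R\|_\infty^{1/2},\qquad \tfrac12\|R\|_\infty^{1/2}\|f_n(t)\|_\infty\le\|W_n(t)\|_\infty\le\|R\|_\infty^{1/2}\|f_n(t)\|_\infty.\tag{7}$$

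**Proposition 8.** *Let $u$ be regular on $[0,T]$, let $b=\mathbb P\operatorname{div}R$, and suppose $C_gC_1\kappa\|R\|_\infty^{1/2}\le\epsilon_\gamma$. For large $n$, the regular solution $u_n$ with datum $u(0)+b+\phi_n$ exists on $[0,T]$. As $n\to\infty$,*
$$\|u_n-u-W_n-m_ne^{t\Delta}b\|_{Z_\gamma}+\|e^{t\Delta}\phi_n-W_n\|_{Z_\gamma}+\sup_t\,[\operatorname{div}A_n(t)-W_n(t)]_\gamma\to0 .$$

*Proof.* Constants here may depend on $u$ and $R$, but not on $n$. By (5) and (6),
$$\sup_{t\le T}t^{1/2+\gamma}\big(\|f_n(t)\|_\infty+m_n(t)\big)\to0.\tag{8}$$
We apply Lemma 6 with $\xi_n=b+\phi_n$ and $v_n=W_n+m_ne^{t\Delta}b$. The size condition follows from (5) and (7). The residual is
$$\mathcal E_n=\big(e^{t\Delta}\phi_n-W_n\big)+\big((1-m_n)e^{t\Delta}b-\mathcal D(W_n\otimes W_n)\big)-\mathcal DG_n,$$
where $G_n=u\otimes v_n+v_n\otimes u+v_n\otimes v_n-W_n\otimes W_n$. Since $\|G_n\|_E\le C(\|f_n\|_\infty+m_n)$, the last term tends to zero by (1) and (8).

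*The first term.* In the $j$-th summand below, $F_n$ and $f_n$ are evaluated at $(\eta_j\cdot x,t)$. We have $\operatorname{div}A_n=W_n+Y_n$ and $\operatorname{div}A_n^T=Y_n'$, where
$$Y_n=\sum_jF_n\,(\eta_j\cdot\nabla a_j)\theta_j,\qquad Y_n'=\sum_jF_n\,(\theta_j\cdot\nabla a_j)\eta_j .$$
By (3), $[Y_n]_\gamma+[Y_n']_\gamma+[\mathbb PY_n']_\gamma\le CN_n^{-\gamma}$, uniformly in $t$. This proves the third convergence in the statement.

The field $\operatorname{div}(A_n-A_n^T)$ is divergence-free, so
$$\phi_n=(W_n+Y_n-Y_n'+2\mathbb PY_n')|_{t=0}.$$
Hence $[\phi_n-W_n(0)]_\gamma\to0$. Moreover,
$$(\partial_t-\Delta)W_n=\sum_j\theta_j\big(f_n\Delta a_j-2\operatorname{div}(f_n\nabla a_j)\big).$$
Duhamel's formula, (1) and (8) give $W_n-e^{t\Delta}W_n(0)\to0$ in $Z_\gamma$. Therefore $e^{t\Delta}\phi_n-W_n\to0$ in $Z_\gamma$.

*The second term.* Put $\beta_j=\operatorname{div}(a_j^2\theta_j\otimes\theta_j)$ and $H_j=f_n(\eta_j\cdot x,t)^2-\langle f_n^2\rangle$. The supports of the $a_j$ are disjoint and $\theta_j\perp\eta_j$, so
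$$\mathbb P\operatorname{div}(W_n\otimes W_n)=-m_n'\,b+\sum_j\mathbb P(\beta_jH_j).$$
The second term therefore equals
$$\int_0^tm_n'(\tau)\big(e^{(t-\tau)\Delta}-e^{t\Delta}\big)b\,d\tau-\sum_j\int_0^te^{(t-\tau)\Delta}\mathbb P(\beta_jH_j(\tau))\,d\tau .$$
The first integral has $E$-norm at most $\|\Delta b\|_E\int_0^T\tau|m_n'|\,d\tau\le\|\Delta b\|_E\int_0^Tm_n\,d\tau$, which tends to zero.

After applying $e^{s\Delta}$, estimate (3) bounds the $E$-norm of the sum by
$$CN_n^{-\gamma}\int_0^t(t+s-\tau)^{-\gamma}\|f_n(\tau)\|_\infty^2\,d\tau\le CN_n^{-\gamma}(t+s)^{-\gamma}.$$
Here we used (4) for $\tau<(t+s)/2$, and $\tau\|f_n(\tau)\|_\infty^2\le C$ for the remaining $\tau$.

Thus $\mathcal E_n\to0$ in $Z_\gamma$, and Lemma 6 applies. ∎

### From a shear stress to a split stress

For each $\theta\in\Lambda$, fix a closed line of direction $\theta$ in $\mathbb R^d/\mathbb Z^d$. If $d\ge3$, choose these lines pairwise disjoint, as generic translates are. Let $\mathcal T_\lambda\subset\mathbb R^d$ be the periodic union of their open $\lambda$-neighbourhoods. Fix $\lambda_0=\lambda_0(d)$ so small that these tubes are embedded, are disjoint if $d\ge3$, and have total density at most $\frac14$.

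For $\lambda\le\lambda_0$, take a bump $\varphi_\theta$ of width $\lambda$ on the $(d-1)$-dimensional torus $\mathbb R^d/(\mathbb Z^d+\mathbb R\theta)$. We regard it as a function on $\mathbb R^d$ supported in the tube of direction $\theta$, normalized so that $\varphi_\theta^2$ has mean $1$. Then
$$\theta\cdot\nabla\varphi_\theta=0,\qquad\varphi_\theta^2\le C\lambda^{1-d},\qquad\varphi_\theta^2-1=\operatorname{div}h_\theta,\qquad|h_\theta|\le C\lambda^{2-d}.\tag{9}$$
Here $h_\theta=\nabla\Delta^{-1}(\varphi_\theta^2-1)$. Its bound holds because the kernel of $\nabla\Delta^{-1}$ in dimension $d-1$ is $O(|x|^{2-d})$.

**Lemma 9.** *Let $S\ne0$ be a shear stress supported in an open set $\Omega\subset B_0$. Let $\delta>0$ and $0<\alpha<2\gamma$. There are $M_0$ and $C'$ such that, for all $M\ge M_0$ and $\lambda\le\lambda_0$, some split stress $R$ supported in $\Omega\cap M^{-1}\mathcal T_\lambda$ satisfies*
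$$[\mathbb P\operatorname{div}(S+R)]_\gamma\le\delta+C'\lambda^{1-d}(\lambda/M)^\alpha,\tag{10}$$
$$\tfrac12\|S\|_\infty\le\|R\|_\infty\le C_d\lambda^{1-d}\|S\|_\infty,\qquad\|R\|_1\le C_d\|S\|_\infty|\Omega|.\tag{11}$$

*Proof.* We first find $\tilde R=\sum_j\tilde a_j^2\theta_j\otimes\theta_j$, with $\theta_j\in\Lambda$ and $\tilde a_j\in C_c^\infty(\Omega)$, such that
$$[\mathbb P\operatorname{div}(S+\tilde R)]_\gamma\le\delta,\qquad\|S\|_\infty\le\max_j\|\tilde a_j\|_\infty^2\le3\|S\|_\infty .$$
For $d\ge3$ the directions will be distinct. For $d=2$ the supports will be disjoint.

*Case $d\ge3$.* Enumerate $\Lambda=\{\theta_j\}$. We have $\sum_j\theta_j\otimes\theta_j=d\,\mathrm{Id}$. Also $S=\sum_jL_j(S)\theta_j\otimes\theta_j$, where $L_j(S)=S_{ii}$ for $\theta_j=e_i$ and $L_j(S)=\pm S_{il}$ for $\theta_j=(e_i\pm e_l)/\sqrt2$.

Take $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on $\operatorname{supp}S$, and put $\tilde a_j=\chi\,(2\|S\|_\infty-L_j(S))^{1/2}$. Then $S+\tilde R$ is a scalar function times $\mathrm{Id}$, so $\mathbb P\operatorname{div}(S+\tilde R)=0$.

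*Case $d=2$.* Treat each summand $\sigma Q$ of $S$ separately, where $Q=\theta\otimes\eta+\eta\otimes\theta$. The vectors $e_\pm=(\theta\pm\eta)/\sqrt2$ belong to $\Lambda$ up to sign, and
$$Q=\mathrm{Id}-2e_-\otimes e_-=2e_+\otimes e_+-\mathrm{Id}.$$
Let $\zeta:\mathbb R\to[0,1]$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. For $\nu>0$, the functions $\tilde a_\mp=|2\sigma|^{1/2}\zeta(\pm\sigma/\nu)$ are smooth and have disjoint supports. Modulo scalar functions times $\mathrm{Id}$,
$$\sigma Q+\tilde a_-^2\,e_-\otimes e_-+\tilde a_+^2\,e_+\otimes e_+=\nu\,\omega(\sigma/\nu)\,Q,\qquad\omega(z)=z\big(1-\zeta(z)^2-\zeta(-z)^2\big).$$
Since $\omega\in C_c^\infty(\mathbb R)$, the right side is $O(\nu)$ and its divergence is $O(1)$. It is supported in $\operatorname{supp}\sigma$. By Lemma 5, a small $\nu$ gives the required $\tilde R$.

*Concentration.* In both cases put $a_j=\tilde a_j\varphi_{\theta_j}(Mx)$. These functions have disjoint supports, so they define a split stress $R$. By (9),
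$$\operatorname{div}(R-\tilde R)=\sum_j\big(\varphi_{\theta_j}^2(Mx)-1\big)\operatorname{div}(\tilde a_j^2\theta_j\otimes\theta_j).$$
Now (2) and (9) give (10). The function $\varphi_\theta^2(Mx)$ has mean $1$ on each cube of side $1/M$, and the $\tilde a_j$ are uniformly continuous. Together with (9), this gives (11) for large $M$, uniformly in $\lambda$. ∎

## 5. The iteration

There are two choices of parameters.

* **Case I** (Theorem 1): $\gamma_k=\gamma:=\gamma_g/2$ for all $k$.
* **Case II** (Theorem 3): $\gamma_k\uparrow\frac12$. We also fix $0<\alpha_k<2\gamma_k$ with $\alpha_k\to1$.

Let $g_*(t)=t^{-1/2}\log^{-2}(eT/t)$, which lies in $L^2(0,T)$. Choose $0<\delta_k\le2^{-k}$ with
$$\delta_kt^{-\gamma_k}\le2^{-k-4}\varepsilon\min\{g(t),g_*(t)\}\quad\text{on }(0,T].$$
We construct decreasing open sets $\Omega_k$, shear stresses $S_k\neq0$ supported in $\Omega_k$, and regular solutions $u_k$ on $[0,T]$ with
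$$u_k(0)=U(0)+\phi_k,\qquad\phi_k=\mathbb P\operatorname{div}S_k .$$

**Stage 0.** Let $\Omega_0=B_0$ and $S_0=\sigma(e_1\otimes e_2+e_2\otimes e_1)$, with $0\ne\sigma\in C_c^\infty(B_0)$. Then $\phi_0\ne0$, because $(\partial_1^2-\partial_2^2)\sigma\ne0$ is a component of its curl. For small $\sigma$, Lemma 6 gives $u_0$ with
$$\|u_0-U\|_{Z_{\gamma_0}}+[\phi_0]_{\gamma_0}\le\delta_0 .$$
Fix $t_0\in(0,T]$ with $c_0:=\|u_0(t_0)-U(t_0)\|_E>0$.

**Stage $k\ge1$.** We make three choices, in the following order.

*1. A time.* Choose $0<\tau_k<t_{k-1}/2$ so small that
$$\sup_t\|W_{k-1}(t)\|_\infty\le g(\tau_k)/k,\qquad\|\mathbf 1_{t\le\tau_k}(1-m_{k-1})W_{k-2}\|_{Z_{\gamma_{k-2}}}\le\delta_{k-2}.\tag{12}$$
The first condition is imposed for $k\ge2$ and the second for $k\ge3$. They can be met because $g(t)\to\infty$ and $m_{k-1}(t)\to1$ as $t\downarrow0$.

*2. A split stress.* Apply Lemma 9 to $S_{k-1}$, with $\gamma=\gamma_k$. This gives $R_k$ supported in $\Omega_k=\Omega_{k-1}\cap M^{-1}\mathcal T_\lambda$.

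In Case I, take $\lambda=\lambda_0$ and $M$ large. We may require
$$|\Omega_k|\le\tfrac12|\Omega_{k-1}|,\qquad|\Omega_k\cap B|\le\tfrac12|\Omega_{k-1}\cap B|+2^{-k}\tau_k^{d/2}\tag{13}$$
for all balls $B$ of radius at most $1$. Indeed, $\mathbf 1_{\mathcal T_{\lambda_0}}(M\cdot)$ converges weak-∗ to a constant at most $\frac14$. This convergence is uniform on the family $\{\mathbf 1_{\Omega_{k-1}\cap B}\}$, which is precompact in $L^1$.

In Case II, take $\lambda^{d-1}=\varrho_k^{\alpha_k}$ and $M=\lambda/\varrho_k$, with $\varrho_k\le2^{-k}$ small. Use (10) with some $\alpha\in(\alpha_k,2\gamma_k)$. As $\varrho_k\to0$ we have $M\to\infty$, and the last term of (10) equals $C'\varrho_k^{\alpha-\alpha_k}\to0$. We also require
$$(\lambda^{d-1}\|S_{k-1}\|_\infty)^{1/2}\le2^{-k}.\tag{14}$$

In both cases, with $b_k=\mathbb P\operatorname{div}R_k$, the quantity $[\phi_{k-1}+b_k]_{\gamma_k}$ can be made arbitrarily small. By Lemma 6, the regular solution $\tilde u$ with datum $U(0)-b_k$ then exists on $[0,T]$ and is arbitrarily close to $u_{k-1}$ in $Z_{\gamma_k}$.

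*3. A wave.* Let $\kappa_k$ be the largest number in $(0,1/C_g]$ with
$$C_1\kappa_k\|R_k\|_\infty^{1/2}\le\min\{\varepsilon/4,\ \epsilon_{\gamma_k}/C_g\}.$$
Apply Proposition 8 to $\tilde u$ and $R_k$, with $\kappa=\kappa_k$ and $n$ large. Relabel the resulting objects as $u_k,W_k,A_k,S_k,\phi_k,f_k,m_k$, and put $t_k=N_n^{-2}$. Then $u_k(0)=U(0)+\phi_k$, as required.

We take the errors in the second choice small enough, and then $n$ large enough. By Proposition 8 and (6), we can thereby ensure that $t_k<\tau_k$, that (7) holds, and that
$$u_k=u_{k-1}+e^{t\Delta}\phi_k-m_ke^{t\Delta}\phi_{k-1}+\rho_k,\qquad e^{t\Delta}\phi_k=W_k+z_k,\tag{15}$$
$$\|\rho_k\|_{Z_{\gamma_k}},\quad\|z_k\|_{Z_{\gamma_k}},\quad\|\mathbf 1_{t\ge\tau_k}W_k\|_{Z_{\gamma_k}},\quad\sup_t\,[\operatorname{div}A_k-W_k]_{\gamma_k}\ \le\ \delta_k,\tag{16}$$
$$m_k(\tau_k)\le\tfrac12,\qquad\sup_{\tau_k\le t\le T}\|u_k(t)-u_{k-1}(t)\|_E\le2^{-k-1}c_0.\tag{17}$$
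This completes the stage. By (5) and (7), $\|W_k(t)\|_\infty\le\frac\varepsilon4g(t)$.

**Size of the stresses.** In Case I, (7) and (11) give
$$(\|S_{k-1}\|_\infty/2)^{1/2}\le\|S_k\|_\infty\le C\|S_{k-1}\|_\infty^{1/2}.$$
Hence $\|S_k\|_\infty$ and $\|R_k\|_\infty$ are bounded above and below by positive constants. By (13), $|\Omega_k|\le C2^{-k}$.

In Case II, $|\Omega_k|\le C\lambda^{d-1}$ and $\|S_k\|_\infty\le C(\lambda^{1-d}\|S_{k-1}\|_\infty)^{1/2}$. Using (14), we find in both cases that $\|S_k\|_\infty|\Omega_k|\le C2^{-k}$. So (4) and (11) give
$$\|W_k\|_{L^2_{t,x}}^2+\|S_k\|_2^2\le C\|R_k\|_1\le C2^{-k}.\tag{18}$$

**The limit.** By (15), (16) and (18), $u_k$ converges in $L^2(D\times(0,T))$ to some $u$. For a divergence-free test field $\varphi$,
$$\int\phi_k\cdot\varphi=-\int S_k:\nabla\varphi\to0 .$$
Hence $u$ is a weak solution with datum $U(0)$. By (17) and (F3), $u$ is regular on $(0,T]$. Also by (17), $\|u(t_0)-U(t_0)\|_E\ge c_0/2$, so $u\ne U$.

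If $\|u(t)\|_\infty$ stayed bounded along a sequence $t\downarrow0$, then $u$ would be bounded, by (F3). This would contradict Proposition 4 with $\Theta=1$. So $u$ is an instantaneous blow-up from $U$.

Summing (15) gives, for every $t>0$,
$$u=U+\sum_{k\ge1}\psi_k(t)W_k+r,\qquad\psi_k=\mathbf 1_{(\tau_{k+2},\tau_k)}(1-m_{k+1}),\qquad r=\sum_{k\ge0}r_k,\tag{19}$$
where
$$r_0=u_0-U-m_1e^{t\Delta}\phi_0,\qquad r_k=\rho_k+(1-m_{k+1})z_k+(1-m_{k+1}-\psi_k)W_k .$$
By (12) and (16), $\|r_k\|_{Z_{\gamma_k}}\le4\delta_k$. Therefore
$$\|r(t)\|_E\le\tfrac\varepsilon2\min\{g(t),g_*(t)\},\tag{20}$$
and in Case I also $r\in Z_\gamma$. Note that $0\le\psi_k\le1$, and that **at each time at most two of the $\psi_k$ are nonzero**.

## 6. Proofs of the theorems

### Properties (a) and (b), in both cases

The first bound in (a) follows from (19), (20) and $\|W_k(t)\|_\infty\le\frac\varepsilon4g(t)$. For the derivative bounds, apply (F3) from the time $(1-c)t$, with $c$ small. This is allowed because $\|u((1-c)t)\|_\infty\le Cg(t)\le Ct^{-1/2}$.

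Let $K=\bigcap_k\overline{\Omega_k}$. Each $\partial\Omega_k$ lies in finitely many cylinders and a sphere, and $|\Omega_k|\to0$. So $K$ is a null set.

Fix $\delta>0$. Only finitely many $\overline{\Omega_k}$ meet $\{\operatorname{dist}(x,K)\ge\delta\}$. By (19) and (20), $|u|\le Lg_*(t)$ on that set, for some $L$. Define
$$y_i(t)=\sup\{|u(x,t)|:\operatorname{dist}(x,K)\ge(1+2^{-i})\delta\}\le Lg_*(t).$$
In (F2), split the space integral at distance $2^{-i-1}\delta$ from $x$. The far part is controlled by (F1) and $u\in L^2_{t,x}$. We obtain
$$y_i\le C_\delta2^{(d+1)i}+\mathcal Ly_{i+1},\qquad\mathcal Ly(t)=CL\int_0^t(t-\tau)^{-1/2}g_*(\tau)y(\tau)\,d\tau .$$
Direct integration gives $\mathcal L1\le CL\log^{-2}(eT/t)$ and $\mathcal Lg_*\le CLg_*/\log(eT/t)$. So $\mathcal L1\le2^{-d-2}$ and $\mathcal Lg_*\le g_*/2$ on some interval $(0,T']$.

Iterating the inequality gives $y_0\le2C_\delta$ on $(0,T']$. Since $u$ is bounded for $t\ge T'$ and $\delta$ is arbitrary, (b) follows.

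### Proof of Theorem 3

In Case II, $\overline{\Omega_k}\subset\overline{B_0}\cap M^{-1}\overline{\mathcal T_\lambda}$. This set is covered by $CM^d/\lambda=C\varrho_k^{\alpha_k-d}$ balls of radius $\varrho_k=\lambda/M$, with $C$ independent of $k$. Since $\alpha_k\to1$ and $\varrho_k\to0$, we get $\mathcal H^s(K)=0$ for every $s>d-1$. ∎

### Proof of Theorem 1 (c)–(f)

We are now in Case I.

**(c)** We have $t_k\in(\tau_{k+1},\tau_k)$. At this time only $\psi_{k-1}$ and $\psi_k$ can be nonzero, and $\psi_k(t_k)\ge\frac12$ by (17). The numbers $\kappa_k\|R_k\|_\infty^{1/2}$ are bounded below, so (5) and (7) give $\|W_k(t_k)\|_\infty\ge c\,g(t_k)$. By (12), the other terms of (19) are at most $g(t_k)/k+Ct_k^{-\gamma}=o(g(t_k))$.

**(d)** By (F1) and (F2), for all $s>0$,
$$\|e^{s\Delta}(u-U)(t)\|_\infty\le Cs^{-(d+1)/2}\int_0^t\big(\|u\|_2^2+\|U\|_2^2\big)\,d\tau.\tag{21}$$
The tensor $A=\sum_k\psi_kA_k$ is uniformly bounded and supported in $B_0$. Put $r'=u-U-\operatorname{div}A$. By (16) and (19), $\|e^{s\Delta}r'(t)\|_\infty\le Cs^{-\gamma}$ for $s\le T$. By (21) and (F1), the same quantity is at most $Cs^{-(d+1)/2}$ for all $s$. Hence
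$$(u-U)(t)=\operatorname{div}\Big(A(t)-\int_0^\infty\nabla e^{s\Delta}r'(t)\,ds\Big),$$
and the tensor in parentheses is bounded uniformly in $t$. This is the $\dot W^{-1,\infty}$ bound, and it implies a uniform $BMO^{-1}$ bound. By (F2), $(u-U)(t)\to0$ as a tempered distribution. Weak-∗ convergence follows.

By (a), $\sqrt t\,\|u(t)\|_\infty$ is bounded. For the Koch–Tataru norm it remains to bound
$$\varrho^{-d}\int_0^{\varrho^2}\!\!\int_B|u|^2$$
over balls $B$ of radius $\varrho\le\sqrt T$. Since $u\in L^2_{t,x}$, we may assume $\varrho\le1$. The terms $U$ and $r$ contribute $O(1)$, because they lie in $L^2_tL^\infty_x$.

Let $k_0$ be the least $k\ge1$ with $\tau_{k+2}<\varrho^2$, and put $x_k=\varrho^{-d}|\Omega_k\cap B|\le C$. By (4) and the bounded overlap of the $\psi_k$, the waves contribute at most $C\sum_{k\ge k_0}x_k$. For $k\ge k_0+2$, (13) gives $x_k\le\frac12x_{k-1}+2^{-k}$. So this sum is bounded uniformly in $B$.

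**(e)** We use the equivalent norm $\big\|s^{1/2}\|e^{s\Delta}\phi\|_\infty\big\|_{L^q(ds/s)}$ on $\dot B^{-1}_{\infty,q}$ [BCD, Theorem 2.34]. By (15),
$$e^{s\Delta}W_k(t)=e^{t\Delta}\big(W_k(s)+z_k(s)\big)-e^{s\Delta}z_k(t).$$
With (16) and (19), this gives $\|e^{s\Delta}(u-U)(t)\|_\infty\le Cg(s)$ for $s\le T$, uniformly in $t$. For $s>T$ we use (21).

For fixed $s$, the map $t\mapsto e^{s\Delta}(u-U)(t)$ is continuous from $[0,T]$ to $L^\infty$. This follows from regularity for $t>0$, and from (21) at $t=0$. Dominated convergence gives (e).

**(f)** We have $\|W_k(t)\|_p\le C2^{-k/p}\|f_k(t)\|_\infty$. Let $\omega_k=\sup_{p\ge2}2^{-k/p}/\Theta(p)$. By (4), (20) and bounded overlap,
$$\int_0^T\|u\|_{\mathcal Y_\Theta}^2\,dt\le C+C\sum_k\omega_k^2 .$$
Splitting the range of $p$ dyadically gives
$$\sum_k\omega_k^2\le\sum_{n\ge1}\Theta(2^n)^{-2}\sum_k2^{-k/2^n}\le C\sum_{n\ge1}2^n\Theta(2^n)^{-2}.$$
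This is finite by Cauchy's condensation test. ∎

### Proof of Theorem 2

Part (ii) follows from Proposition 4 and Theorem 1(f). In part (i), if $\mathcal X\subset L^2$, uniqueness follows from Proposition 4 with $\Theta=1$.

Suppose $\mathcal X\not\subset L^2$. Take a nonnegative nonincreasing $G_0\in\mathcal X\setminus L^2$, and $0<\gamma<\min\{1/p,1/2\}$. Set
$$G_1(t)=t^{-\gamma}+\sum_{n\ge0}4^{-n}G_0(2^{-n}t),\qquad g=\min\{G_1,t^{-1/2}\}.$$
The dilation $G\mapsto G(\cdot/2)$ has norm at most $2$ on $\mathcal X$, because $G(\cdot/2)$ is equimeasurable with the sum of two disjoint copies of $G\mathbf 1_{(0,T/2)}$. Hence $G_1$ and $g$ lie in $\mathcal X$. Also $G_1(t/2)\le4G_1(t)$, so $g$ is a gauge.

If $g$ were in $L^2$, monotonicity would give $tg(t)^2\to0$. Then $g=G_1\ge G_0$ near $0$, which is impossible. So $g\notin L^2$, and Theorem 1 provides a second solution with $\|u(\cdot)\|_\infty\in\mathcal X$. ∎
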